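\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\F}[1]{\mathcal{F}(#1)}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Free spaces over proper metric spaces and Hausdorff dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Lipschitz-free space over a proper metric space of finite Hausdorff dimension $s$ has the $(1+2s)$-bounded approximation property. If the metric space is also purely $1$-unrectifiable, its free space is a dual space with the metric approximation property. The dimension condition is optimal: there are compact purely $1$-unrectifiable spaces, whose covering numbers exceed polynomial growth as slowly as one wishes, with a free space failing the approximation property. We also construct a compact metric space whose little H\"older spaces all fail the approximation property, and a compact space of Hausdorff dimension two whose free space fails the metric approximation property.
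\end{abstract}

\maketitle

\section{Introduction}

Let $(M,d)$ be a metric space with a base point $0$, and let $Lip_0(M)$ be the Banach space of real Lipschitz functions vanishing at $0$, normed by the Lipschitz constant. The evaluations $\delta_x$, $x\in M$, span a closed subspace $\F{M}$ of $Lip_0(M)^*$, the Lipschitz-free space over $M$, and $\F{M}^*=Lip_0(M)$. A Lipschitz map from $M$ into a Banach space which vanishes at $0$ extends to an operator on $\F{M}$ whose norm is its Lipschitz constant. In particular, the identity of a Banach space $X$ extends to a contraction $\beta:\F{X}\to X$. If $0\in N\subset M$, then $\F{N}$ is isometrically a subspace of $\F{M}$. These facts can be found in \cite{GK,W}. All Banach spaces below are real.

\medskip

\noindent A Banach space has the approximation property (AP) when its identity is a limit of finite-rank operators, uniformly on compact sets. If the operators can be taken of norm at most $\lambda$, it has the $\lambda$-bounded approximation property ($\lambda$-BAP); the BAP means the $\lambda$-BAP for some $\lambda$. The $1$-BAP is the metric approximation property (MAP).

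A metric space is proper if its closed balls are compact. It is purely $1$-unrectifiable if it contains no bi-Lipschitz copy of a compact subset of $\R$ of positive measure.

\medskip

\noindent Dalet \cite{D1,D2} showed that $\F{M}$ is a dual space with the MAP when $M$ is proper and either countable or ultrametric. The duality part of this result has since found its final form: by a theorem of Aliaga, Gartland, Petitjean and Proch\'azka \cite{AGPP}, the free space over a proper space $M$ is a dual exactly when $M$ is purely $1$-unrectifiable. Less is known about approximation. Lancien and Perneck\'a \cite{LP} obtained the BAP for doubling spaces from the extension operators of Lee and Naor \cite{LN}, which are also available in finite Nagata dimension \cite{NS}. Together with \cite{AGPP}, this gives the MAP for proper purely $1$-unrectifiable spaces in these classes (see \cite{T} for subsets of $\R^n$). A countable compact space need not belong to either class. The MAP also holds for a generic proper metric on a zero-dimensional space \cite{ST}.

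In the other direction, Godefroy and Ozawa \cite{GO} found a compact convex set, and H\'ajek, Lancien and Perneck\'a \cite{HLP} a Cantor set, whose free space fails the AP. These constructions rely on rectifiable sets of positive length, so they do not produce dual spaces. Properness is essential in Dalet's theorem: Smith (see \cite{S,J}) found a countable complete discrete space whose free space fails the BAP, and a countable uniformly discrete example is given in \cite{O}.

\medskip

\noindent This leaves the question whether the free space over a proper space has the MAP whenever it is a dual. In this article we show that the answer is positive in finite Hausdorff dimension, and that this is the exact limit in terms of Hausdorff measures. In Section 2 we prove that $\F{M}$ has the $(1+2\dim_H M)$-BAP for every proper $M$ of finite Hausdorff dimension. Hence ``countable'' may be replaced in Dalet's theorem by ``purely $1$-unrectifiable of finite Hausdorff dimension'', for instance by ``of length zero''. In Section 3 we construct compact spaces, only barely infinite-dimensional, whose free spaces are duals without the AP. In Section 4 we give a counterexample among the H\"older metrics studied by Kalton \cite{K}. Finally, Section 5 shows that without pure unrectifiability the MAP can fail in dimension two, and that the constant of the BAP has to grow with the dimension.

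\section{Proper metric spaces of finite Hausdorff dimension}

We write $\overline B(x,r)$ for a closed ball, $\Ha^s$ for the $s$-dimensional Hausdorff measure and $\dim_H$ for the Hausdorff dimension. As in \cite{D2}, $S$ denotes the space of all $f\in Lip_0(M)$ for which $|f(x)-f(y)|/d(x,y)$ tends to $0$ uniformly, both when $d(x,y)\to0$ and when $\max\{d(0,x),d(0,y)\}\to\infty$. For compact $M$ this is the little Lipschitz space $lip_0(M)$.

\medskip

\noindent Our main result is the following.

\begin{thm}\label{main}
Let $M$ be a proper metric space with $s=\dim_H M<\infty$. Then $\F{M}$ has the $(1+2s)$-BAP. Moreover, the following are equivalent:
\begin{enumerate}
\item $M$ is purely $1$-unrectifiable;
\item $\F{M}$ is isometrically isomorphic to $S^*$ and has the MAP.
\end{enumerate}
\end{thm}

\noindent Two known results will be used for the second assertion. By \cite[Theorem B]{AGPP}, a proper space $M$ is purely $1$-unrectifiable if and only if $\F{M}$ is a dual space, and then $\F{M}=S^*$ isometrically. By a theorem of Grothendieck \cite[Theorem 1.e.15]{LT}, a separable dual space with the AP has the MAP.

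The finite-rank operators come from a random partition. Partitions by balls of random radii are classical \cite{LS}, and their use for Lipschitz extension and approximation goes back to \cite{LN,LP}. Here the radii have heavy tails and the largest ball has priority. This makes the estimate independent of the number and of the relative sizes of the balls.

\begin{lem}\label{random}
Let $K$ be a metric space covered by balls $\overline B(x_i,r_i)$, where $1\le i\le N$ and $r_i>0$. Let $p,w_1,\dots,w_N>0$ and let $R_1,\dots,R_N$ be independent positive random variables with
$$\Prob(R_i\le u)=\exp(-w_iu^{-p}),\qquad u>0.$$
Put $T_i=r_i+R_i$. For $x\in K$, let $\pi(x)=x_i$, where $i$ is the index with the largest $T_i$ among those for which $x\in\overline B(x_i,T_i)$. Then for all $x,y\in K$,
$$\E\, d(\pi(x),\pi(y))\le\Big(1+2p+2(p+1)\,\E\max_i\frac{r_i}{R_i}\Big)\,d(x,y).$$
\end{lem}

\begin{proof}
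The $T_i$ are almost surely distinct, so $\pi$ is well defined. Fix $x\ne y$ and set
$$\Delta=d(x,y),\qquad a_i=\max\big\{r_i,\ \min\{d(x,x_i),d(y,x_i)\}\big\}.$$
The ball $\overline B(x_i,T_i)$ meets $\{x,y\}$ exactly when $T_i\ge a_i$. Let $I$ be the index of the largest such ball. If $T_I\ge a_I+\Delta$, this ball contains both points and $\pi(x)=\pi(y)$. In all cases the balls selected for $x$ and for $y$ have radius at most $T_I$, so $d(\pi(x),\pi(y))\le\Delta+2T_I$. Therefore
\begin{equation}\label{cut}
\E\, d(\pi(x),\pi(y))\le\Delta+2\,\E\big[T_I\mathbf 1_{\{T_I<a_I+\Delta\}}\big].
\end{equation}

\noindent Let $F_i$ be the distribution function of $T_i$. For $t>r_i$ define
$$q_i(t)=\frac{F_i'(t)}{F_i(t)}=pw_i(t-r_i)^{-p-1},\qquad H_i(t)=F_i(t)\prod_{j\ne i}F_j(\max\{a_j,t\}).$$
The function $H_i$ is nondecreasing. We have $I=i$ when $T_i\ge a_i$ and $T_j<\max\{a_j,T_i\}$ for all $j\ne i$. By independence, for every Borel set $A$,
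\begin{equation}\label{density}
\Prob(I=i,\ T_i\in A)=\int_{A\cap(a_i,\infty)}q_i(t)H_i(t)\,dt.
\end{equation}
The function
$$k_i(t)=tq_i(t)=pw_i\big((t-r_i)^{-p}+r_i(t-r_i)^{-p-1}\big)$$
is positive and convex, and
$$-k_i'(t)=\Big(p+(p+1)\frac{r_i}{t-r_i}\Big)q_i(t).$$
Put $\psi_i=k_iH_i$. Monotonicity of $H_i$ and convexity of $k_i$ give
$$\psi_i(t)-\psi_i(t+\Delta)\le\big(k_i(t)-k_i(t+\Delta)\big)H_i(t)\le-\Delta\,k_i'(t)H_i(t).$$
Since $0\le\psi_i(t)\le tF_i'(t)$, the function $\psi_i$ is bounded and tends to $0$ at infinity. Letting $B\to\infty$ in the identity
$$\int_{a_i}^{a_i+\Delta}\psi_i=\int_{a_i}^{B}\big(\psi_i(t)-\psi_i(t+\Delta)\big)\,dt+\int_B^{B+\Delta}\psi_i,$$
we obtain
$$\int_{a_i}^{a_i+\Delta}tq_i(t)H_i(t)\,dt\le\Delta\int_{a_i}^\infty\Big(p+(p+1)\frac{r_i}{t-r_i}\Big)q_i(t)H_i(t)\,dt.$$
We sum over $i$ and use \eqref{density} on both sides:
$$\E\big[T_I\mathbf 1_{\{T_I<a_I+\Delta\}}\big]\le\Delta\Big(p+(p+1)\,\E\frac{r_I}{R_I}\Big).$$
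With \eqref{cut}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume first that $M$ is compact. Fix $p>t>s$, and $q\ge1$ such that $q(1-t/p)\ge t$. Let $0<\eps<1$. Since $\Ha^t(M)=0$ and $M$ is compact, it is covered by finitely many balls $\overline B(x_i,r_i)$ with $r_i>0$ and $\sum r_i^t\le\eps$. Apply Lemma \ref{random} with $w_i=r_i^t$.

The variables $e_i=w_iR_i^{-p}$ are standard exponential, and $r_i/R_i=r_i^{1-t/p}e_i^{1/p}$. As $r_i\le1$, we get
$$\Big(\E\max_i\frac{r_i}{R_i}\Big)^q\le\sum_ir_i^{q(1-t/p)}\,\E\, e_i^{q/p}\le\Gamma(1+q/p)\,\eps.$$
Thus the map $\Phi:M\to\F{M}$ defined by $\Phi(x)=\E\,\delta_{\pi(x)}$ has Lipschitz constant at most $1+2p+o(1)$ as $\eps\to0$. Its values lie in the span of the $\delta_{x_i}$.

Next, $\max r_i\le\eps^{1/t}$ and $\Prob(\max R_i>u)\le\eps u^{-p}$. Taking $u=\eps^{1/(2p)}$, we find for all $x\in M$
$$\norm{\Phi(x)-\delta_x}\le\E\,d(\pi(x),x)\le\eps^{1/t}+\eps^{1/(2p)}+\sqrt\eps\,\operatorname{diam}M.$$
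So the operators $\delta_x\mapsto\Phi(x)-\Phi(0)$ have finite rank, have norm at most $1+2p+o(1)$, and converge strongly to the identity as $\eps\to0$. Hence $\F{M}$ has the $\lambda$-BAP for every $\lambda>1+2s$. Multiplying the operators by scalars close to $1$ gives the $(1+2s)$-BAP.

\medskip

\noindent Now let $M$ be proper. For $n\ge1$, let $\theta_n$ be equal to $1$ on $[0,n]$, to $1-\frac1n\log(u/n)$ for $u\in[n,ne^n]$, and to $0$ beyond. Then $|\theta_n'(u)|\le1/(nu)$. If $a=d(0,x)\le b=d(0,y)$, it follows that
$$\norm{\theta_n(a)\delta_x-\theta_n(b)\delta_y}\le\theta_n(b)d(x,y)+a\big(\theta_n(a)-\theta_n(b)\big)\le\Big(1+\frac1n\Big)d(x,y).$$
Thus $\delta_x\mapsto\theta_n(d(0,x))\delta_x$ defines an operator of norm at most $1+1/n$ from $\F{M}$ into $\F{\overline B(0,ne^n)}$. These operators converge strongly to the identity. Each ball is compact and has dimension at most $s$, so composing with the operators of the first part shows that $\F{M}$ has the $(1+2s)$-BAP.

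\medskip

\noindent If (1) holds, then $\F{M}=S^*$ is a separable dual with the AP, so it has the MAP. Conversely, (2) implies (1) by \cite{AGPP}.
\end{proof}

\noindent The first part of the next statement contains Dalet's theorem on countable proper spaces. The second extends the result of \cite{ANPP} on countable complete spaces.

\begin{cor}
\
\begin{enumerate}
\item If $M$ is proper and $\Ha^1(M)=0$, then $\F{M}$ is isometric to $S^*$ and has the MAP.
\item If $M$ is complete and each of its compact subsets has finite Hausdorff dimension, then $\F{M}$ has the AP.
\end{enumerate}
\end{cor}

\begin{proof}
In (1), $M$ is purely $1$-unrectifiable and has dimension at most $1$. For (2), it is proved in \cite{ANPP} that the free space over a complete space has the AP if every compact subset is contained in a subset whose free space has the AP.
\end{proof}

\section{Purely $1$-unrectifiable spaces of infinite dimension}

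For a compact space $K$, let $N(K,r)$ be the least number of sets of diameter at most $r$ needed to cover $K$. A bound $N(K,r)\le r^{-s}$ for small $r$ implies $\dim_HK\le s$. We show that the exponent cannot be allowed to grow at all.

\begin{thm}\label{slow}
Let $\varphi:(0,1)\to[0,\infty)$ satisfy $\lim_{r\to0}\varphi(r)=\infty$. There is a compact purely $1$-unrectifiable metric space $K$ such that $N(K,r)\le r^{-\varphi(r)}$ for all small $r$, and $\F{K}=lip_0(K)^*$ fails the AP.
\end{thm}

\noindent We will use Grothendieck's criterion \cite[Theorem 1.e.4]{LT}: a Banach space $X$ fails the AP if and only if there are sequences $(a_i)$ in $X$ and $(a_i^*)$ in $X^*$ with
\begin{equation}\label{trace}
\sum_i\norm{a_i^*}\norm{a_i}<\infty,\qquad\sum_ia_i^*(x)a_i=0\ \ (x\in X),\qquad\sum_ia_i^*(a_i)\ne0.
\end{equation}
We also need the existence of a closed subspace of $\ell_3$ failing the AP (\cite{Da}; see \cite[Section 2.d]{LT}).

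The idea of transferring a failure of the AP from $X$ to $\F{K}$ by differentiating a product measure comes from \cite{GK,GO}, and it was adapted to Cantor sets in \cite{HLP}. In these papers a bounded lifting of all of $X$ is constructed. We use instead a product of finite sets, and a lifting which is controlled only on consecutive blocks of coordinates. The first lemma is the elementary step behind the method of \cite{GK}.

\begin{lem}\label{deriv}
Let $E$ be a finite-dimensional subspace of a Banach space $X$, and let $p$ be a smooth compactly supported probability density on $E$. For every Lipschitz function $f$ on $E$ and every $v\in E$,
$$\Big|\int_Ef(z)\,\partial_vp(z)\,dz\Big|\le\norm f_L\norm v.$$
The formula $D_pv=-\int_E\partial_vp(z)\,\delta_z\,dz$ defines a linear contraction $D_p:E\to\F{X}$ with $\beta D_pv=v$.
\end{lem}

\begin{proof}
A change of variables gives
$$-\int_E f\,\partial_vp=\lim_{t\to0}\int_E\frac{f(z+tv)-f(z)}t\,p(z)\,dz.$$
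This proves the inequality. For linear $f$ the limit is $f(v)$, whence $\beta D_pv=v$.
\end{proof}

\begin{lem}\label{grid}
Let $(b_k,b_k^*)_{k\ge1}$ be a biorthogonal system in a Banach space $X$, and let $V$ be the linear span of the $b_k$. Given integers $0=n_0<n_1<\cdots$, put $E_m=\operatorname{span}\{b_k:n_{m-1}<k\le n_m\}$. Let $(\rho_m)$ be a summable sequence of positive numbers and let $0<\eps\le1$. There are finite sets $K_m$ with $0\in K_m\subset\rho_mB_{E_m}$ such that, for the compact set
$$K=\Big\{\sum_mz_m:\ z_m\in K_m\Big\},$$
there is a linear map $L:V\to\F{K}$ satisfying:
\begin{enumerate}
\item $\norm{Lv}\le2\norm v$ for all $m\ge1$ and $v\in E_m+E_{m+1}$;
\item $\norm{\beta Lv-v}\le\eps\norm v$ for all $v\in V$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $P_m$ be the bounded projection onto $E_m$ given by the biorthogonal system. Choose a smooth probability density $p_m$ on $E_m$ supported in $\rho_mB_{E_m}$, and let $\nu$ be the product of the measures $p_m\,dz$ on $\prod_m\rho_mB_{E_m}$. For $v\in V$, let $\sigma_m(v)$ be the signed measure obtained from $\nu$ by replacing its $m$-th factor with $-\partial_{P_mv}p_m\,dz$. Its total variation is at most $C_m\norm v$ for some constant $C_m$. The sum $\sigma(v)=\sum_m\sigma_m(v)$ is finite and depends linearly on $v$.

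Set $C_0=0$ and choose $h_m>0$ with
$$h_m(C_{m-1}+C_m+C_{m+1})\le\eps2^{-m}.$$
Let $K_m$ be a finite $h_m$-net of $\rho_mB_{E_m}$ containing $0$. Let $q_m:\rho_mB_{E_m}\to K_m$ be a Borel map with $\norm{q_m(z)-z}\le h_m$. We define
$$Q(z)=\sum_mq_m(z_m)\in K,\qquad Lv=\int\delta_{Q(z)}\,d\sigma(v)(z).$$

\noindent Let $v\in E_m+E_{m+1}$ and let $f$ be $1$-Lipschitz on $X$. In the integral $\int f(Q(z))\,d\sigma(v)$, replace $q_m(z_m)$ and $q_{m+1}(z_{m+1})$ by $z_m$ and $z_{m+1}$. The error is at most
$$(h_m+h_{m+1})(C_m+C_{m+1})\norm v\le\norm v.$$
Once the other coordinates are fixed, the new integral is that of a $1$-Lipschitz function on $E_m+E_{m+1}$ against $-\partial_v(p_m\otimes p_{m+1})$. By Lemma \ref{deriv} it is at most $\norm v$. This proves (1).

Since $\partial_{P_mv}p_m$ has integral zero, we have
$$\int Q\,d\sigma_m(v)=-\int_{E_m} q_m(z)\,\partial_{P_mv}p_m(z)\,dz.$$
By Lemma \ref{deriv} this vector is within $h_mC_m\norm v$ of $P_mv$. Summing over $m$ gives (2).
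\end{proof}

\begin{proof}[Proof of Theorem \ref{slow}]
Let $X$ be a separable reflexive space without the AP. By Markushevich's theorem \cite[Section 1.f]{LT}, it has a biorthogonal system $(b_k,b_k^*)$ such that $\norm{b_k}=1$, the span $V$ of the $b_k$ is dense, and the $b_k^*$ separate points.

Take sequences as in \eqref{trace}, with $\norm{a_i^*}\le1$ and $\sum\norm{a_i}<\infty$. Each $a_i$ is the sum of a series of elements of $V$ whose norms add up to at most $2\norm{a_i}$. After reindexing, we may therefore assume that $a_i\in V$ for all $i$. Fix $0<\eps\le1$ with
\begin{equation}\label{choice}
\eps\sum_i\norm{a_i}<\Big|\sum_ia_i^*(a_i)\Big|.
\end{equation}

\noindent We choose increasing sequences $(i_m)$ and $(n_m)$ inductively, starting from $i_0=n_0=0$. Write $|v|_m=\sum_{k\le n_m}|b_k^*(v)|$; this is a continuous seminorm on $X$. Given $n_{m-1}$, first take $i_m$ such that
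\begin{equation}\label{tails}
\sum_{i>i_m}|a_i|_{m-1}\le2^{-m}.
\end{equation}
Then take $n_m$ such that $a_1,\dots,a_{i_m}\in\operatorname{span}\{b_k:k\le n_m\}$. Finally, choose $\rho_m>0$ so that $\rho_1\le1/72$, $\rho_{m+1}\le\rho_m/2$, and $\varphi(r)\ge2n_m$ whenever $r<8\rho_m$. Let $K$ and $L$ be given by Lemma \ref{grid}.

\medskip

\noindent We first estimate the covering numbers. Let $8\rho_{m+1}\le r<8\rho_m$, so that $r<1/9$. Every point of $K$ is within $2\rho_{m+1}\le r/4$ of the unit ball of $E_1+\dots+E_m$. This ball has an $r/4$-net with at most $(1+8/r)^{n_m}$ points. Hence
$$N(K,r)\le(9/r)^{n_m}\le r^{-2n_m}\le r^{-\varphi(r)}.$$

\noindent Next, suppose that $\gamma:C\to K$ is bi-Lipschitz, with $C\subset\R$ compact of positive measure. Extend $\gamma$ affinely over the gaps of $C$. Since $X$ is reflexive, the extension is differentiable almost everywhere, hence at some non-isolated point $t$ of $C$. The lower Lipschitz bound gives $\gamma'(t)\ne0$. But each $b_k^*$ takes finitely many values on $K$, so $b_k^*\circ\gamma$ is locally constant on $C$, and $b_k^*(\gamma'(t))=0$ for all $k$. This is a contradiction. Thus $K$ is purely $1$-unrectifiable, and $\F{K}=lip_0(K)^*$ by \cite{AGPP}.

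\medskip

\noindent It remains to verify \eqref{trace} in $\F{K}$ for the vectors $La_i$ and the functions $f_i=a_i^*|_K$, which have norm at most $1$. Let $v\in E_1+\dots+E_{m+1}$. Write $v=v'+v''$ with $v'=\sum_{k\le n_{m-1}}b_k^*(v)b_k$ and $v''\in E_m+E_{m+1}$. By Lemma \ref{grid}(1), $\norm{Lv'}\le2|v|_{m-1}$ and $\norm{Lv''}\le2(\norm v+|v|_{m-1})$. Therefore
\begin{equation}\label{local}
\norm{Lv}\le2\norm v+4|v|_{m-1}.
\end{equation}
We apply this to $a_i$ for $i_m<i\le i_{m+1}$. With \eqref{tails} it gives $\sum_i\norm{La_i}<\infty$.

Now fix $x\in K$ and put
$$v_m=\sum_{i\le i_m}a_i^*(x)a_i=-\sum_{i>i_m}a_i^*(x)a_i.$$
The first expression shows that $v_m\in E_1+\dots+E_m$. The second shows that $\norm{v_m}\to0$ and $|v_m|_{m-1}\le2^{-m}\norm x$. By \eqref{local}, $Lv_m\to0$, that is, $\sum_if_i(x)La_i=0$. By linearity and density, $\sum_i\langle f_i,\mu\rangle La_i=0$ for every $\mu\in\F{K}$.

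Finally, $\sum_i\langle f_i,La_i\rangle=\sum_ia_i^*(\beta La_i)$ is nonzero by Lemma \ref{grid}(2) and \eqref{choice}. So $\F{K}$ fails the AP.
\end{proof}

\noindent We can now determine all the Hausdorff measures which may replace countability in Dalet's theorem. Let $h:[0,\infty)\to[0,\infty)$ be continuous and increasing with $h(0)=0$, and let $\Ha^h$ be the associated Hausdorff measure.

\begin{cor}\label{gauge}
The following are equivalent:
\begin{enumerate}
\item there is $s>0$ such that $h(r)\ge r^s$ for all small $r$;
\item $\F{M}$ has the BAP for every proper $M$ with $\Ha^h(M)=0$;
\item $\F{M}$ has the MAP for every proper purely $1$-unrectifiable $M$ with $\Ha^h(M)=0$;
\item $\F{K}$ has the AP for every compact purely $1$-unrectifiable $K$ with $\Ha^h(K)=0$.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem \ref{main}, (1) implies (2) and (3), and each of these implies (4). If (1) fails, there is a sequence $(r_k)$ in $(0,1)$, strictly decreasing to $0$, with $h(r_k)\le r_k^{k+1}$. Apply Theorem \ref{slow} with $\varphi=k$ on $(r_{k+1},r_k]$. Then $N(K,r_k)h(r_k)\le r_k$ for large $k$, so $\Ha^h(K)=0$ and (4) fails.
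\end{proof}

\section{H\"older metrics}

If $(K,d)$ is compact and $0<\alpha<1$, then $(K,d^\alpha)$ is purely $1$-unrectifiable. Its free space is the dual of the little H\"older space $lip_0(K,d^\alpha)$ (see \cite{K,W}). These are the classical examples of dual free spaces, and the AP can fail for them too.

\begin{thm}\label{holder}
There is a compact convex subset $K$ of $c_0$ such that, if $d$ is the distance of $c_0$, both $\F{K,d^\alpha}$ and $lip_0(K,d^\alpha)$ fail the AP for every $\alpha\in(0,1)$.
\end{thm}

\noindent We use the quantitative form of Davie's construction \cite[Theorem 2.d.3]{LT}. It gives an infinite matrix $A=(a_{ij})$ with finitely supported rows $a_i$ such that
$$A^2=0,\qquad\sum_ia_{ii}\ne0,\qquad\sum_i\norm{a_i}_\infty^r<\infty\quad\text{for all }r>2/3.$$
The matrix may be taken real: multiply it by a scalar to make the trace real, then replace each complex entry by the corresponding real $2\times2$ block. Put $\lambda_i=\max\{\norm{a_i}_\infty,2^{-i}\}$. Applying the same permutation to the rows, the columns and the $\lambda_i$, we may assume that $(\lambda_i)$ is nonincreasing. Then
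\begin{equation}\label{decay}
\norm{a_i}_\infty\le\lambda_i=O(i^{-\theta})\qquad\text{for every }\theta<3/2.
\end{equation}

\begin{proof}[Proof of Theorem \ref{holder}]
Set
$$l_i=\log(i+2)\ge1,\qquad\rho_i=\frac1{l_i\sqrt i},\qquad t_i=\frac{\rho_i}{\lambda_i},\qquad\sigma^2=\sum_i\rho_i^2<\infty.$$
For $x\in\R^\N$ put $\norm x_*=\sup_j|x_j|/l_j$, and consider the vector space
$$Y=\Big\{x\in\R^\N:\ \norm x_*<\infty\ \text{ and }\ \sum_ix_ia_{ij}=0\text{ for all }j\Big\}.$$
The series converge uniformly on $\norm\cdot_*$-bounded sets, by \eqref{decay}. Since $A^2=0$, every row $a_i$ belongs to $Y$. For a number $R\ge1$, to be chosen independently of $\alpha$, let
$$K=\{x\in Y:\norm x_*\le R\},\qquad d(x,y)=\sup_j\frac{|x_j-y_j|}{l_j^2}.$$
The map $x\mapsto(x_j/l_j^2)$ identifies $(K,d)$ with a compact convex subset of $c_0$. We have $d(x,0)\le R$ on $K$, and $d(x,y)\le\norm{x-y}_\infty$.

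\medskip

\noindent Let $(g_i)$ be independent standard Gaussian variables, and define $G=(G_j)$ by $G_j=\sum_it_ia_{ij}g_i$. Each $G_j$ is a centered Gaussian variable of variance at most $\sigma^2$. By the Borel--Cantelli lemma, $\norm G_*<\infty$ almost surely. The variable $\sum_iG_ia_{ij}$ belongs to the closed span of the $g_k$ in $L_2$, and its covariance with $g_k$ is $t_k\sum_ia_{ki}a_{ij}=0$. So it vanishes, and $G\in Y$ almost surely. The random vector
$$G^{i}=G-t_ig_ia_i\in Y$$
is independent of $g_i$, and $\norm{G-G^i}_\infty\le\rho_i|g_i|$.

For $x\in Y$ put $\chi(x)=\min\{1,\max\{0,2-2\norm x_*/R\}\}$. This function vanishes outside $K$ and satisfies $|\chi(x)-\chi(y)|\le2\norm{x-y}_\infty/R$. Fix $\alpha\in(0,1)$ and define the Bochner integrals
$$\mu_i=t_i^{-1}\,\E\big[g_i\,\chi(G)\,\delta_G\big]\in\F{K,d^\alpha},$$
where $\chi(G)\delta_G=0$ if $G\notin K$. The coordinate function $f_i(x)=x_i$ is $l_i^2$-Lipschitz for $d$. So it belongs to $lip_0(K,d^\alpha)$, with norm at most $2Rl_i^2$. We check the three conditions in \eqref{trace}.

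\medskip

\noindent Let $f$ be in the unit ball of $Lip_0(K,d^\alpha)$ and extend $F=\chi f$ by zero to $Y$. Since $|f|\le R^\alpha$, we have for $x,y\in Y$
$$|F(x)-F(y)|\le\norm{x-y}_\infty^\alpha+R^\alpha\min\{1,2\norm{x-y}_\infty/R\}\le3\norm{x-y}_\infty^\alpha.$$
As $\E[g_iF(G^i)]=0$, it follows that
$$|\langle f,\mu_i\rangle|=t_i^{-1}\big|\E\big[g_i(F(G)-F(G^i))\big]\big|\le3t_i^{-1}\rho_i^\alpha\,\E|g_i|^{1+\alpha}\le3\lambda_i\rho_i^{\alpha-1}.$$
Hence $\norm{f_i}\norm{\mu_i}\le6R\,l_i^3\,i^{(1-\alpha)/2}\lambda_i$. This is summable, by \eqref{decay} with $(3-\alpha)/2<\theta<3/2$.

\medskip

\noindent Next let $x\in K$. By \eqref{decay}, $\sum_i(x_i/t_i)^2\le R^2\sum_il_i^4\,i\,\lambda_i^2<\infty$. So $\xi=\sum_ix_it_i^{-1}g_i$ converges in $L_2$. For every $j$ we have $\E[\xi G_j]=\sum_ix_ia_{ij}=0$. These variables are jointly Gaussian, so $\xi$ is independent of $G$. Therefore
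\begin{equation}\label{null}
\sum_if_i(x)\mu_i=\E\big[\xi\,\chi(G)\,\delta_G\big]=0.
\end{equation}

\noindent Finally, we write $G_i=G^i_i+t_ia_{ii}g_i$ and use $\E[g_iG^i_i\chi(G^i)]=0$ to obtain
$$\langle f_i,\mu_i\rangle=a_{ii}\,\E[g_i^2\chi(G)]+t_i^{-1}\,\E\big[g_iG^i_i\big(\chi(G)-\chi(G^i)\big)\big].$$
The last term has absolute value at most $2\sigma\lambda_i/R$. When $R\to\infty$, the quantity $\E[g_i^2\chi(G)]\in[0,1]$ tends to $1$. By dominated convergence, $\sum_i\langle f_i,\mu_i\rangle\to\sum_ia_{ii}\ne0$. The numbers $\langle f_i,\mu_i\rangle$ do not depend on $\alpha$, so we can fix one $R$ for which their sum is nonzero.

\medskip

\noindent By \eqref{null} and density, the sequences $(\mu_i)$ and $(f_i)$ satisfy \eqref{trace} in $\F{K,d^\alpha}$. Also, for $f\in lip_0(K,d^\alpha)$, the series $\sum_i\langle f,\mu_i\rangle f_i$ converges in norm and vanishes at every point by \eqref{null}. So \eqref{trace} holds in $lip_0(K,d^\alpha)$ as well, with the roles of the two sequences exchanged.
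\end{proof}

\section{Finite-dimensional spaces without the metric approximation property}

We return to Theorem \ref{main} and show that its constant cannot be replaced by $1$, or by any number independent of the dimension.

\begin{thm}\label{nomap}
\
\begin{enumerate}
\item There is a compact metric space $K$, which is the union of a two-dimensional convex set and a countable set, such that $\F{K}$ fails the MAP.
\item There is $c>0$ such that, for every $n\ge1$, some compact metric space of Hausdorff dimension $n$ has a free space failing the $\lambda$-BAP for all $1\le\lambda<c\sqrt n$.
\end{enumerate}
\end{thm}

\noindent Both parts come from the following variant of the argument of \cite{GO}.

\begin{lem}\label{layers}
Let $X$ be a separable infinite-dimensional Banach space and $V\neq\{0\}$ a finite-dimensional subspace. There is a compact set $K\subset X$, the union of $B_V$ and a countable set, with the following property. If $\F{K}$ has the $\lambda$-BAP, then for every $\eps>0$ there is a finite-rank operator $T$ on $X$ with $\norm T\le\lambda$ and $\norm{Tv-v}\le\eps\norm v$ for all $v\in V$.
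\end{lem}

\begin{proof}
Let $W_m=V\oplus V_m$, $V_m\ne\{0\}$, be increasing finite-dimensional subspaces with dense union. Choose smooth probability densities $p$ on $V$ and $p_m$ on $V_m$, supported in $B_V$ and in $\frac1mB_{V_m}$ respectively. By Lemma \ref{deriv}, $D_{p\otimes p_m}$ is a contraction from $W_m$ into $\F{B_V+\frac1mB_X}$. For $v\in V$, the definition gives
$$\norm{D_{p\otimes p_m}v-D_pv}\le\frac1m\int_V|\partial_vp|.$$
Finitely supported elements are dense in a free space and $W_m$ is finite-dimensional. So there are a finite set $A_m\subset B_V+\frac1mB_X$ containing $0$ and an operator $L_m:W_m\to\F{A_m}$ with $\norm{L_m-D_{p\otimes p_m}}\le1/m$. The set $K=B_V\cup\bigcup_mA_m$ is compact, and $D_p(V)\subset\F{K}$.

If $\F{K}$ has the $\lambda$-BAP, take a finite-rank operator $U$ on $\F{K}$ with $\norm U\le\lambda$ and $\norm{UD_p-D_p}\le\eps$. The operators $\beta UL_m:W_m\to X$ have norm at most $\lambda(1+1/m)$, and they all take values in one finite-dimensional space. A subsequence therefore converges pointwise on $\bigcup_mW_m$. The limit extends to a finite-rank operator $T$ on $X$ with $\norm T\le\lambda$. On $V$ we have $T=\beta UD_p$, and $\beta D_p$ is the identity, which gives the required estimate.
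\end{proof}

\begin{proof}[Proof of Theorem \ref{nomap}]
(1) Let $V\subset L_3[0,1]$ be the space of affine functions. Let $Z$ be a closed subspace of $L_3[0,1]$ without the AP, and put $X=Z+V$. Since $Z$ is complemented in $X$, the space $X$ fails the AP. Let $K$ be given by Lemma \ref{layers}, and suppose that $\F{K}$ has the MAP. Then there are finite-rank contractions $T_n$ on $X$ with $T_nv\to v$ for all $v\in V$. As $X$ is separable and reflexive, we may assume that $(T_n)$ converges in the weak operator topology to a contraction $T$. This contraction fixes $V$ pointwise.

For $v\in V\setminus\{0\}$, consider the functional $J_v(x)=\int_0^1x\,|v|\,v$ on $X$. It has norm $\norm v^2$ and takes the value $\norm v^3$ at $v$. The functional $J_v\circ T$ has the same value at $v$ and no larger norm. Since $X$ is smooth, $J_v\circ T=J_v$. Thus, for $x\in X$, the function $y=Tx-x$ satisfies
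$$\int_0^1y(t)\,|t-a|\,(t-a)\,dt=0\qquad\text{for all }a\in\R.$$
Differentiating twice in $a$ gives $\int_0^ay=\int_a^1y$ for all $a\in[0,1]$, so $y=0$. Hence $T$ is the identity.

The convex set of finite-rank contractions has the same closure in the weak and in the strong operator topology. It follows that $X$ has the MAP, a contradiction.

\medskip

\noindent (2) We use two theorems of Pisier. By \cite{P2}, $\ell_1$ embeds isometrically into a separable Banach space $X$ such that $X$ and $X^*$ have cotype $2$. By \cite{P1}, for such a space there is a constant $C$ such that every finite-rank operator $T$ on $X$ factors through a Hilbert space as $T=BA$ with $\norm A\norm B\le C\norm T$.

Apply Lemma \ref{layers} with $V=\ell_1^n\subset X$. The set $K$ has Hausdorff dimension $n$. If $\F{K}$ has the $\lambda$-BAP, take $T$ as in the lemma with $\eps=1/2$. For $v\in V$ we then have
$$\frac{\norm v}{2\norm B}\le\norm{Av}\le\norm A\norm v.$$
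The Banach--Mazur distance from $\ell_1^n$ to $\ell_2^n$ is $\sqrt n$, so $\sqrt n\le2C\lambda$.
\end{proof}

\begin{rem}
Theorem \ref{main} gives the MAP for proper purely $1$-unrectifiable spaces of finite Hausdorff dimension. None of these three hypotheses can be removed, by \cite{O}, Theorem \ref{nomap} and Theorem \ref{slow} respectively. Two quantitative questions about spaces which are not purely $1$-unrectifiable are not settled here. The optimal constant of the BAP in dimension $n$ lies between $c\sqrt n$ and $1+2n$, and we do not know its order of growth. We also do not know whether the MAP can fail for a compact space whose Hausdorff dimension lies in $[1,2)$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{AGPP} R. J. Aliaga, C. Gartland, C. Petitjean and A. Proch\'azka, \emph{Purely 1-unrectifiable metric spaces and locally flat Lipschitz functions}, Trans. Amer. Math. Soc. 375 (2022), 3529--3567.

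\bibitem{ANPP} R. J. Aliaga, C. No\^us, C. Petitjean and A. Proch\'azka, \emph{Compact reduction in Lipschitz-free spaces}, Studia Math. 260 (2021), 341--359.

\bibitem{D1} A. Dalet, \emph{Free spaces over countable compact metric spaces}, Proc. Amer. Math. Soc. 143 (2015), 3537--3546.

\bibitem{D2} A. Dalet, \emph{Free spaces over some proper metric spaces}, Mediterr. J. Math. 12 (2015), 973--986.

\bibitem{Da} A. M. Davie, \emph{The approximation problem for Banach spaces}, Bull. London Math. Soc. 5 (1973), 261--266.

\bibitem{GK} G. Godefroy and N. J. Kalton, \emph{Lipschitz-free Banach spaces}, Studia Math. 159 (2003), 121--141.

\bibitem{GO} G. Godefroy and N. Ozawa, \emph{Free Banach spaces and the approximation properties}, Proc. Amer. Math. Soc. 142 (2014), 1681--1687.

\bibitem{HLP} P. H\'ajek, G. Lancien and E. Perneck\'a, \emph{Approximation and Schur properties for Lipschitz free spaces over compact metric spaces}, Bull. Belg. Math. Soc. Simon Stevin 23 (2016), 63--72.

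\bibitem{J} M. Jung, \emph{Approximation properties of Banach spaces and their Lipschitz-free spaces}, arXiv:2612.10642.

\bibitem{K} N. J. Kalton, \emph{Spaces of Lipschitz and H\"older functions and their applications}, Collect. Math. 55 (2004), 171--217.

\bibitem{LP} G. Lancien and E. Perneck\'a, \emph{Approximation properties and Schauder decompositions in Lipschitz-free spaces}, J. Funct. Anal. 264 (2013), 2323--2334.

\bibitem{LN} J. R. Lee and A. Naor, \emph{Extending Lipschitz functions via random metric partitions}, Invent. Math. 160 (2005), 59--95.

\bibitem{LT} J. Lindenstrauss and L. Tzafriri, \emph{Classical Banach Spaces I}, Springer, 1977.

\bibitem{LS} N. Linial and M. Saks, \emph{Low diameter graph decompositions}, Combinatorica 13 (1993), 441--454.

\bibitem{NS} A. Naor and L. Silberman, \emph{Poincar\'e inequalities, embeddings, and wild groups}, Compos. Math. 147 (2011), 1546--1572.

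\bibitem{O} OpenAI, \emph{A uniformly discrete counterexample to bounded approximation in Lipschitz-free spaces}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{P1} G. Pisier, \emph{Un th\'eor\`eme sur les op\'erateurs lin\'eaires entre espaces de Banach qui se factorisent par un espace de Hilbert}, Ann. Sci. \'Ecole Norm. Sup. 13 (1980), 23--43.

\bibitem{P2} G. Pisier, \emph{Counterexamples to a conjecture of Grothendieck}, Acta Math. 151 (1983), 181--208.

\bibitem{S} R. J. Smith, \emph{Lipschitz-free spaces and descriptive set theory}, abstract of a talk at the FAME 2026 conference.

\bibitem{ST} R. J. Smith and F. Talimdjioski, \emph{Lipschitz-free spaces over properly metrisable spaces and approximation properties}, arXiv:2308.14121.

\bibitem{T} F. Talimdjioski, \emph{Lipschitz-free spaces over Cantor sets and approximation properties}, arXiv:2305.07591.

\bibitem{W} N. Weaver, \emph{Lipschitz Algebras}, 2nd ed., World Scientific, 2018.

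\end{thebibliography}

\end{document}
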